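# Exact decompositions of complete hypergraphs into bounded-degree spanning hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ehard and Joos proved that a quasirandom hypergraph can be approximately decomposed into any family of bounded-degree spanning hypergraphs. We prove an exact version for complete and nearly complete hosts. The obvious divisibility conditions suffice, provided their moduli do not depend on a vanishing proportion of the vertices. For fixed uniformity and large order, this proves the Bailey–Stevens conjecture on tight Hamilton decompositions and the Baranyai–Katona wreath conjecture, and it solves the hypergraph Oberwolfach problem. For graphs, it shows that a large $K_n$ decomposes into any family of bounded-degree regular spanning graphs whose degrees sum to $n-1$.

## 1. Introduction

A $k$-graph $G$ *decomposes into* $H_1,\dots,H_m$ if its edges can be partitioned into copies of $H_1,\dots,H_m$. For pieces of bounded order, the existence theorems of Keevash [K1] and of Glock, Kühn, Lo and Osthus [GKLO] show that divisibility is the only obstruction in large complete hosts. For spanning pieces the best previous results are as follows.

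* **Approximate decompositions** into arbitrary bounded-degree pieces were found by Kim, Kühn, Osthus and Tyomkyn [KKOT] for graphs and by Ehard and Joos [EJ] for hypergraphs. For tight cycles see also [BF, JKS].
* **Exact results for graphs** use special features of the pieces. They cover 2-factors [GJKKO, KS], bounded-degree trees [JKKO] and graphs with many leaves [ABCT].
* **Exact results for hypergraphs** cover perfect matchings (Baranyai [B1], recently extended to Dirac hypergraphs by Cheng, Glock and Lane [CGL]) and factors with components of bounded order, such as resolvable designs [K2]. For tight Hamilton cycles in general uniformity, only approximate decompositions of $K_n^{(k)}$ were known.

We prove an exact theorem for pieces of arbitrary shape, including expanders.

Let $H_1,\dots,H_m$ be $k$-graphs on disjoint vertex sets of size $n$; isolated vertices are allowed. The degree of a set is the number of edges containing it. For a set $Z$ of vertices define:

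* $g_1(Z)$, the gcd of $\deg x-\deg y$ over all $x,y\notin Z$ lying in the same $H_i$;
* $g_j(Z)$ for $2\le j<k$, the gcd of $\deg S$ over all $j$-sets $S\not\subseteq Z$.

Put $g_j=g_j(\emptyset)$. Thus $g_1=0$ exactly when every $H_i$ is regular, and congruence modulo $0$ means equality. The family is *$c$-robust* if $g_j(Z)=g_j$ for all $j$ whenever $|Z|\le cn^k$.

**Theorem 1.** *For all $k\ge2$, $\Delta\ge1$ and $c>0$ there are $\varepsilon>0$ and $n_0$ such that the following holds for $n\ge n_0$. Let $G$ be an $n$-vertex $k$-graph in which every $(k-1)$-set has degree at least $(1-\varepsilon)n$. Let $H_1,\dots,H_m$ be a $c$-robust family of $n$-vertex $k$-graphs, each with at least $cn$ edges and maximum vertex degree at most $\Delta$. Then $G$ decomposes into $H_1,\dots,H_m$ if and only if*

1. $e(G)=\sum_i e(H_i)$;
2. $\deg_G(v)\equiv\sum_i\deg_{H_i}(x_i)\pmod{g_1}$ *for every vertex $v$, where the $x_i\in V(H_i)$ are arbitrary;*
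3. $g_j\mid\deg_G(S)$ *for every $j$-set $S$ with $2\le j<k$.*

For $(k-\ell)\mid n$, a *Hamilton $\ell$-cycle* is a copy of the $k$-graph on $\mathbb Z_n$ whose edges are the intervals of length $k$ starting at multiples of $k-\ell$. For $\ell=k-1$ this is the *tight cycle* of length $n$. A *wreath* is defined in the same way, for any $n$, using the intervals that start at multiples of $k$ in $\mathbb Z_n$.

**Corollary 2.** *Fix $k$ and $\Delta$, and let $n$ be sufficiently large.*

**(a)** *$K_n$ decomposes into any family of $n$-vertex regular graphs whose degrees are at most $\Delta$ and sum to $n-1$.*

**(b)** *Suppose $m=\binom{n-1}{k-1}/k$ is an integer, and each of $H_1,\dots,H_m$ is an $n$-vertex disjoint union of tight cycles of length at least $k+2$. Then $K_n^{(k)}$ decomposes into $H_1,\dots,H_m$.*

**(c)** *If $0\le\ell<k$, $(k-\ell)\mid n$ and $\frac n{k-\ell}\mid\binom nk$, then $K_n^{(k)}$ decomposes into Hamilton $\ell$-cycles.*

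**(d)** *$K_n^{(k)}$ decomposes into wreaths.*

Part (a) settles a problem raised in [GJKKO] and repeated in [KS]. Part (b) proves the hypergraph Oberwolfach conjecture of Glock, Kühn and Osthus [GKO] and its strengthening by Ehard and Joos [EJ]. Part (c) was conjectured by Kühn and Osthus [KO], and its tight case is the Bailey–Stevens conjecture [BS] for large $n$. Part (d) is the conjecture of Baranyai and Katona [B2, PT] for large $n$.

*Proof of Corollary 2.* If $G$ is complete and all $H_i$ are regular, condition 2 follows from condition 1. This gives (a).

In a tight cycle of length at least $k+2$ and for $2\le j<k$, the sets $\{1,\dots,j\}$ and $\{1,\dots,j-1,j+1\}$ have degrees $k-j+1$ and $k-j$. So $g_j(Z)=1$ unless $Z$ contains all $mn=\binom nk$ vertices. This gives (b).

In a Hamilton $\ell$-cycle, the first and last vertices of an edge lie together in no other edge. The cycle is either regular or has at least $n/k$ vertices of each of two consecutive degrees. So for $|Z|<mn/k$ we have $g_j(Z)=1$ for $j\ge2$, and $g_1(Z)=g_1\in\{0,1\}$. This gives (c).

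If $d=\gcd(n,k)$, a wreath is a Hamilton $(k-d)$-cycle. Also $n/d$ divides $\binom nk$, since $k\binom nk=n\binom{n-1}{k-1}$. So (d) follows from (c). ∎

Robustness cannot simply be dropped. For odd $n$, take $C_n$ with one chord, the disjoint union of $K_2$ and $C_{n-2}$, and $(n-5)/2$ copies of $C_n$. Conditions 1–3 hold for $K_n$. In a decomposition, however, the vertex degrees would force the chord and the $K_2$ onto the same edge. We also note that, unlike [EJ], Theorem 1 does not treat quasirandom hosts of small density.

**Method.** The overall scheme is that of Delcourt and Postle [DP] and Keevash [K3]. We reserve a sparse random $k$-graph, push all errors into it, and correct them with an absorber.

Our absorber works by permuting the images of a few far-apart vertices of an embedded $H_i$. This changes boundedly many edges, in a way that depends only on the links of those vertices. Section 5 shows that such moves can perform any bounded change allowed by divisibility, adapting the exchange and elimination ideas of [K3]. Section 6 finds a sparse set of bounded changes that generates every possible error.

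The absorber is much larger than the error it can correct. We therefore need an approximate decomposition theorem that tolerates such a hole in the host, which we prove in Section 4. Embedding in rounds by pseudorandom matchings follows [EJ], and fractional correction of the host is in the spirit of the regularity boosting of [GKLO].

## 2. Conventions and tools

Fix $k,\Delta,c$. The word *bounded* and the notation $O(\cdot),\Omega(\cdot)$ refer to constants depending only on these. Hierarchies $a\ll b$ are chosen from right to left and may also depend on them. We ignore rounding where it is harmless.

Conditions 1–3 are clearly necessary, so we assume them. Then $m\le n^{k-1}/c$. Put $V=V(G)=[n]$ and $D=k\Delta$. Two vertices of $H_i$ are *neighbours* if they lie in a common edge, and distances refer to this relation. Closed neighbourhoods $N[x]$ have size at most $D$. The *link* of $x$ is the $(k-1)$-graph $\{e\setminus\{x\}:x\in e\}$ on the neighbours of $x$; it may be empty.

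A family of subsets of $V$, with repetitions allowed, is *$\theta$-sparse* if every $S$ with $0\le|S|<k$ lies in at most $\theta n^{k-|S|}$ members. For a $k$-graph it suffices to check $|S|=k-1$.

A *signed $j$-graph* $f$ is a finitely supported integer function on $j$-sets. We write $f=f^+-f^-$ and $\deg_f(S)=\sum_{e\supseteq S}f(e)$. The *edges* of $f$ are the members of its support, and $V(f)$ is their union. We call $f$ *simple* if its values lie in $\{0,\pm1\}$. We regard vertices as variables, so that $f$ is a squarefree homogeneous polynomial. A *$j$-octahedron* is a product $\prod_{i=1}^j(a_i-b_i)$ on $2j$ distinct vertices.

We use the inequalities of Chernoff and McDiarmid, and four further results.

**(T1)** [GKLO, Theorem 1.1]. Let $L$ be a nonempty $r$-graph. Call a signed $r$-graph *$L$-divisible* if, for $0\le i<r$, the degree of each $i$-set is divisible by the gcd of the degrees of $i$-sets in $L$. For every $b$ and all large $N$, every $L$-divisible $r$-graph obtained from $K_N^{(r)}$ by deleting at most $b$ edges decomposes into copies of $L$.

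**(T2)** [GJ, W]. A signed $j$-graph in which all $(j-1)$-sets have degree zero is a sum of $j$-octahedra. On a set of at least $2j$ vertices, a signed $(j-1)$-graph $h$ is the vector of $(j-1)$-degrees of some signed $j$-graph if $(j-|S|)\mid\deg_h(S)$ whenever $|S|\le j-1$.

**(T3)** [EGJ, Theorem 1.2]. For each $r\ge2$ there is $\varepsilon_0>0$ such that the following holds for large $d$. Take an $r$-graph with edge set $E$, vertex degrees at most $d$ and pair degrees at most $d^{2/3}$, and a set of nonnegative weight functions on $E$. Suppose there are at most $\exp(d^{\varepsilon_0^2})$ edges and at most that many functions. Then some matching $M$ satisfies $w(M)=(1\pm d^{-\varepsilon_0})w(E)/d$ for each given $w$ with $w(E)\ge d^{4/3}\max w$.

**(T4)** (See [HLW].) Every finite set carries an *expander*: a graph of bounded degree whose edge expansion is bounded below. By max-flow min-cut, an integer function on the set with sum zero and bounded values is a bounded integer combination of the vectors $1_a-1_{a'}$, where $aa'$ is an edge.

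Finally, let $\mathcal T$ be a finite family closed under taking subsets, and let $S\in\mathcal T$. For any function $F$,
$$\sum_{T\in\mathcal T}\ \sum_{T'\subseteq T}(-1)^{|T\setminus T'|}F(T'\cap S)=F(S).\tag{1}$$
Indeed, the inner sum vanishes unless $T\subseteq S$, and the rest is Möbius inversion.

## 3. Two embedding lemmas

The first lemma places a structure built with auxiliary vertices inside $V$.

**Lemma 3.** *Let $1/n\ll\theta\ll1/K\ll1/b$, and let $W$ be a finite set disjoint from $V$. Consider a family of subsets of $V\cup W$, called cells. Suppose each cell has at most $b$ vertices, each vertex of $W$ lies in at most $b$ cells, and the intersections of the cells with $V$ are $\theta$-sparse. Let $J$ be a $\theta$-sparse $k$-graph.*

*Then there is a map $V\cup W\to V$ that fixes $V$ and is injective on each cell, such that the images of the cells are $K^k\theta$-sparse. Moreover, the $k$-sets that lie in a cell and meet $W$ have distinct images, none of them in $J$.*

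*Proof.* We place the vertices of $W$ one at a time. The *load* of $S\subseteq V$ is the number of cells whose current image contains $S$. We keep the load of each $j$-set, $j<k$, at most $K^j\theta n^{k-j}$. For $1\le j<k$ call a $j$-set *full* if its load exceeds half this bound. Call a $k$-set full if it has positive load or lies in $J$. By double counting, each $T$ with $|T|<k$ has at most $2bn/K$ full extensions $T\cup\{v\}$.

We map $w$ to a vertex $v$ such that $T\cup\{v\}$ is not full for any subset $T$ of the current image of a cell containing $w$. For every $w'\in W$ we also keep the map injective on the union of the cells containing $w'$. These rules exclude at most $2^{b+1}b^2n/K+b^4<n$ vertices. Only loads of non-full sets increase, each by at most $b$, so the bounds persist.

Two $k$-sets completed in different steps get different images by the first rule. Two completed in the same step do so by the second. ∎

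The second lemma completes partial embeddings. Call a $k$-graph $X$ on $V$ *$p$-typical* if any $t\le2\Delta$ distinct $(k-1)$-sets have $p^tn\pm n^{2/3}$ common neighbours in $X$. Given an injective partial map from $V(H_i)$ to $V$, an edge is *finished* if all its vertices are mapped. The *stub* of an unfinished edge is the image, possibly empty, of its mapped vertices.

**Lemma 4.** *Let $\beta,p\in(0,1]$ and $1/n\ll\alpha\ll\beta,p$. Let $X$ be $p$-typical and let $J$ be an $\alpha$-sparse $k$-graph. For $i\in I\subseteq[m]$ let $\phi_i$ be an injective partial map from $V(H_i)$ to $V$, and suppose the family of all stubs is $\alpha$-sparse. Assume one of the following.*

**(a)** *$|I|\le\alpha n^{k-1}$, and each $\phi_i$ is defined on at most $\alpha n$ vertices.*

**(b)** *Each $\phi_i$ is undefined on at most $\alpha n$ vertices, each $v\in V$ is missed by at most $\alpha n^{k-1}$ maps, and all finished edges have distinct images.*

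*Then there are sets $U_i$ containing the unmapped vertices, and bijections $V(H_i)\to V$ agreeing with $\phi_i$ outside $U_i$, with the following property. The edges meeting the $U_i$ are mapped to distinct edges of $X\setminus J$, and these form a $\beta$-sparse $k$-graph. In case (a), $U_i$ is just the unmapped set. In case (b), the old images of finished edges meeting the $U_i$ are $\beta$-sparse.*

*Proof.* Choose $\alpha\ll\gamma\ll\kappa\ll\zeta\ll\xi\ll\beta,p$. Put $d=p^{2\Delta}/(4D)$ and $\gamma_j=\gamma(2k/\kappa)^j$.

*The sets $U_i$.* In case (b), let $Z_i$ contain each vertex of $H_i$ independently with probability $\gamma$. Let $U_i$ consist of the unmapped vertices and all $N[y]$ with $y\in Z_i$, and erase $\phi_i$ on $U_i$. A set $S$ lies in at most $n^{k-|S|}$ images of finished edges. So by McDiarmid's inequality, with high probability the old images of finished edges meeting the $U_i$ are $O(\gamma)$-sparse, and
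$$\text{the stubs are }O(\gamma)\text{-sparse and each }v\text{ is missed by }O(\gamma n^{k-1})\text{ maps.}\tag{2}$$
In case (a), (2) holds by hypothesis.

*Controlling degrees.* We treat the $H_i$ in turn, revealing $Z_i$ when we reach $H_i$. Let $Y$ be the set of new edges used for earlier graphs. For $2\le j<k$ call a $j$-set *full* if its degree in $Y$ exceeds $\gamma_jn^{k-j}$. Call the edges of $Y\cup J$ full as well. An injective extension of $\phi_i$ is *valid* if it maps the finished edges meeting $U_i$ into $X$, and maps no set that lies in an edge and meets $U_i$ onto a full set.

If we use only valid extensions, then $\deg_Y(S)\le2\gamma_jn^{k-j}$ for $1\le j=|S|<k$. For $j=1$ this follows from (2). For $j\ge2$, one graph adds at most $\Delta$ to the degree, and once $S$ is full its degree grows only through stubs containing $S$. Hence $Y$ stays $\beta$-sparse. By double counting, each nonempty set has at most $\kappa n$ full one-vertex extensions.

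Let $F$ be the set of vertices missed by $\phi_i$, and let $s=|F|=|U_i|$. We may assume that $s\ge\gamma n/2$ and that:

* any at most $2\Delta$ sets of size $k-1$ have at least $ds$ common $X$-neighbours in $F$;
* each nonempty set has $O(\kappa s)$ full extensions by a vertex of $F$;
* at least $s/(4D)$ vertices $y$ satisfy $N[y]\subseteq U_i$.

In case (a) this is immediate. In case (b), $Z_i$ is independent of $Y$. With exponentially small failure probability we have $|Z_i|\ge\gamma n/2$ and, for any fixed $A\subseteq V$,
$$\gamma|A|-\alpha n\le|A\cap F|\le D\gamma|A|+2\alpha n.$$
A union bound gives the listed properties. It remains to find a valid bijection for this one graph.

*Planting movable vertices.* The *context* of a vertex $x$ is the family of images of the mapped parts of the sets $e\setminus\{x\}$ with $x\in e$. A vertex $v$ *fits* a context $\Gamma$ if it lies in no member of $\Gamma$, forms an edge of $X$ with each member of size $k-1$, and forms no full set with a subset of a member. Mapping $x$ to an unused vertex that fits its context preserves validity.

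Choose $\xi s$ vertices $y$ whose sets $N[y]\subseteq U_i$ are disjoint. Embed these sets one after another, each $y$ after its neighbours, mapping every vertex to a uniformly random unused vertex that fits its context.

Call $y$ *useful for* $(v,\Gamma)$ if $v$ fits the context of $y$ and the image of $y$ fits $\Gamma$. Fix $(v,\Gamma)$. At each step in embedding $N[y]$, validity and usefulness together require membership in at most $2\Delta$ neighbourhoods and exclude $O(\xi s)$ further vertices. So at least $ds/2$ of the at most $s$ choices meet both requirements. Thus $y$ is useful with conditional probability at least $(d/2)^D$. There are polynomially many pairs $(v,\Gamma)$, so we can fix an outcome in which each has at least $\xi(d/2)^Ds/2$ useful vertices.

*Finishing.* Split the rest of $U_i$ into $D^2$ classes, each with pairwise distances at least 3, and treat the classes in turn. In each class, map vertices to unused fitting vertices for as long as possible. We claim that fewer than $\zeta s$ vertices of the class remain.

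Suppose not. Then the unused set $F'$ also has size at least $\zeta s$. For a remaining vertex $x$, let $N_x$ be the common neighbourhood of the $t_x$ sets of size $k-1$ in its context. These sets are different for different $x$. By typicality, the functions $1_{N_x}-p^{t_x}$ have pairwise inner products $O(n^{2/3})$, so their sum has Euclidean norm $O(n^{4/3})$. By Cauchy–Schwarz, some $x$ has $|N_x\cap F'|\ge p^\Delta\zeta s/2$. Fullness excludes only $O(\kappa s)$ of these vertices, so $x$ could have been mapped. This proves the claim.

For each remaining $x$, with context $\Gamma$, take an unused $v$ and a not yet moved $y$ that is useful for $(v,\Gamma)$. Put $x$ in the place of $y$ and move $y$ to $v$. This preserves validity. It changes no context of another unmapped vertex in the class or of another planted $y$. We need at most $D^2\zeta s$ moves in total, so useful vertices never run out. ∎

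## 4. Approximate decomposition

In the next result, the leftover $\alpha$ may be much smaller than the defect $\eta$ of the host. Let $\bar d_i$ be the average vertex degree of $H_i$.

**Proposition 5.** *Let $\eta\ll1$ and $1/n\ll\varepsilon\ll\alpha$. Let $G'$ be a $k$-graph on $V$ in which every $(k-1)$-set has degree at least $(1-\eta)n$. Let $I\subseteq[m]$ satisfy $\sum_{i\in I}e(H_i)=e(G')\pm\varepsilon n^k$. Assume one of the following.*

**(A)** *The vertex degrees of $G'$ differ by at most $\varepsilon n^{k-1}$.*

**(B)** $\sum_{i\in I}\sum_{x\in V(H_i)}(\deg x-\bar d_i)^2\ge cn^k/8$.

*Then there are injective partial maps $\phi_i$, $i\in I$, that have $\alpha$-sparse stubs and satisfy (b) of Lemma 4. The images of the finished edges lie in $G'$ and cover all of $G'$ except for an $\alpha$-sparse $k$-graph.*

The proof occupies this section. We write $\operatorname{av}$ for the uniform average, and densities are taken with respect to the uniform measure.

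### 4.1 Target distributions

Let $\chi:V^k\to\{0,1\}$ be the indicator of the tuples that are edges of $G'$ or have a repeated entry. Put $\rho=\chi/\operatorname{av}\chi$ and $a(v)=\operatorname{av}_T\rho(v,T)=1+O(\eta)$, where $T\in V^{k-1}$. Define
$$\sigma(v,T)=\operatorname{av}_u\ (a(v)-a(u))\,\frac{\chi(v,T)\chi(u,T)}{\operatorname{av}_{T'}\chi(v,T')\chi(u,T')}.$$
Then $\sigma=O(\eta)\chi$, $\operatorname{av}_v\sigma(v,T)=0$ and $\operatorname{av}_T\sigma(v,T)=a(v)-1$.

In case (A) put $\lambda_x=1$ for all $x$. In case (B) put $\lambda_x=\lambda(\deg x-\bar d_i)$ for $x\in V(H_i)$, choosing $\lambda=O(1)$ so that $\sum_x(\lambda_x-1)\deg x=0$. For each edge $e$ of each $H_i$ define a density on $V^e$ by
$$\rho_e(\phi)=\rho(\phi)+\sum_{x\in e}(\lambda_x-1)\,\sigma\big(\phi(x),\phi|_{e\setminus\{x\}}\big).$$
For $S\subsetneq e$, its marginal $\rho_S$ is $1+O(\eta)$. It does not depend on $e$, because the terms with $x\notin S$ average to zero. In particular $\rho_{\{x\}}=1+\lambda_x(a-1)$, and we use this formula for isolated $x$ too. A *face* is a subset of an edge or a single vertex.

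Suppose a random map $\phi$ has density $\rho_S$ on every face $S$. By the choice of the $\lambda_x$,
$$\sum_e\mathbb P(\phi(e)=g)=1+O(\varepsilon),\qquad\sum_{x\in V(H_i)}\mathbb P(\phi(x)=v)=1+O(\varepsilon)\tag{3}$$
for all $g\in G'$, $i\in I$ and $v\in V$. The first sum runs over the edges of all $H_i$ with $i\in I$.

### 4.2 A local random process

Order the vertices of each $H_i$, and let $N^-(x)$ be the set of earlier neighbours of $x$.

**Lemma 6.** *There are functions $q_x:V^{N^-(x)}\times V\to[0,2]$ with $\operatorname{av}_vq_x(\omega,v)=1$ and the following property. If the vertices are mapped in order, with $x$ going to $v$ with probability $q_x(\phi|_{N^-(x)},v)/n$, then every face $S$ has density $\rho_S$. Also, $q_x$ vanishes whenever an edge with last vertex $x$ would be sent to a tuple with $\chi=0$.*

*Proof.* Take $\eta\ll\theta\ll1$. We construct functions $q_x\le1+\theta$ in order.

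Let $\omega$ be the random restriction of $\phi$ to $N^-(x)$. Its density is at most $(1+\theta)^D$. Let $\mathcal T$ be the family of $T\subseteq N^-(x)$ for which $T\cup\{x\}$ is a face. For $T\in\mathcal T$, the density of $\omega_T$ is $\rho_T=1+O(\eta)$. Hence:

$(*)$ Given any value of $\omega_T$, the other coordinates have density at most $1+O(\theta)$. In particular they are within total variation distance $O(\theta)$ of uniform.

Let $\chi_x(\omega,v)$ be the product of $\chi(v,\omega_T)$ over all $T\in\mathcal T$ of size $k-1$. Call $(\omega_T,v)$ *void* if $|T|=k-1$ and $\chi(v,\omega_T)=0$. We have $\operatorname{av}_v\chi_x=1-O(\eta)$. By the density bound in $(*)$, also $\mathbb E[\chi_x\mid\omega_T]=1-O(\eta)$ at non-void pairs.

Consider a real function $q$ that vanishes where $\chi_x=0$ and has $\operatorname{av}_vq=1$. Its *residuals* are
$$r_T(\omega_T,v)=\frac{\rho_{T\cup\{x\}}(\omega_T,v)}{\rho_T(\omega_T)}-\mathbb E[q(\omega,v)\mid\omega_T]\qquad(T\in\mathcal T).$$
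We need them all to be zero. They vanish at void pairs, have $\operatorname{av}_vr_T=0$, and satisfy $\mathbb E[r_T\mid\omega_{T'}]=r_{T'}$ for $T'\subseteq T$. Let $\|r\|$ be their largest absolute value. For $q=\chi_x/\operatorname{av}_v\chi_x$ we have $\|r\|=O(\eta)$.

Put
$$h=\sum_{T\in\mathcal T}\sum_{T'\subseteq T}(-1)^{|T\setminus T'|}r_{T'},\qquad h'=\chi_x\Big(h-\frac{\operatorname{av}_v\chi_xh}{\operatorname{av}_v\chi_x}\Big).$$
Let $S\in\mathcal T$. By $(*)$, both $\mathbb E[r_{T'}\mid\omega_S]$ and $r_{T'\cap S}$ are within $O(\theta\|r\|)$ of the uniform average of $r_{T'}$ over the coordinates in $T'\setminus S$. So (1) gives $\mathbb E[h\mid\omega_S]=r_S+O(\theta\|r\|)$.

Since $\operatorname{av}_vh=0$, we have $\operatorname{av}_v\chi_xh=O(\eta\|r\|)$. Therefore $\mathbb E[h'\mid\omega_S]=r_S+O(\theta\|r\|)$ as well; at void pairs both $\mathbb E[h'\mid\omega_S]$ and $r_S$ vanish.

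Replacing $q$ by $q+h'$ thus preserves the two conditions on $q$, changes $q$ by $O(\|r\|)$, and at least halves $\|r\|$. The iterates converge to a function $q_x=(1+O(\eta))\chi_x$ with zero residuals. ∎

We now fix the order. Colour each $H_i$ with $D$ colours so that neighbours differ. Split each colour class into $D^{2D}$ parts, each with pairwise distances greater than $2D$. This gives $t=D^{2D+1}$ *rounds*, which we list colour by colour, and we order the vertices by round.

Let $A(y)$ be the smallest set containing $N[y]$ and closed under taking earlier neighbours. It lies within distance $D$ of $y$, so it has at most one vertex in each round.

### 4.3 Reserving resources for the rounds

The *resources* are the edges of $G'$ and the pairs $(i,v)\in I\times V$. A vertex $x\in V(H_i)$ *uses* $(i,\phi(x))$ and the images of the edges with last vertex $x$. Let $\pi_\ell(r)$ be the expected number of uses of the resource $r$ in round $\ell$. By (3), $\sum_\ell\pi_\ell(r)=1+O(\varepsilon)$.

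Take $\varepsilon\ll\delta\ll\alpha$. Give each resource $r$ an independent random *label*, equal to $\ell$ with probability $\tilde\pi_\ell(r)$ proportional to $\pi_\ell(r)+\delta/t$. For $x$ in round $\ell$ and $(\omega,v)$ with distinct entries, put
$$\tilde q_x(\omega,v)=q_x(\omega,v)\prod_{r\text{ used by }x}\frac{1[r\text{ has label }\ell]}{\tilde\pi_\ell(r)}=O_\delta(1).$$
Put $\tilde q_x=0$ if there is a repeated entry. Different $v$ involve disjoint sets of resources. So with high probability $\operatorname{av}_v\tilde q_x(\omega,v)=1+o(1)$ for all $x$ and all injective $\omega$.

The *labelled process* uses the normalised $\tilde q_x$ in place of $q_x$. It uses a resource only in the round given by its label. In particular it is injective on every $A(y)$.

A *statistic* is a sum $W=\sum_yW(y)$ over all vertices $y$, where $W(y)$ is a bounded nonnegative function of $\phi|_{N[y]}$. We claim that the labels can be fixed so that the labelled process has the following means.

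| Statistic | Scale $b$ | Mean |
|---|---|---|
| $W_S$: edges whose image contains a given $j$-set $S$, for $0\le j<k$ | $n^{k-j}$ | $\deg_{G'}(S)\pm\delta b$ |
| $W'_v$: vertices mapped to $v$ | $n^{k-1}$ | $\lvert I\rvert\pm\delta b$ |
| $W_r$: uses of the resource $r$ | $1$ | at most $1+2\delta$ |
| $W_{r,r'}$: vertices using both $r$ and $r'\ne r$ | | $O_\delta(1/n)$ |

Any $j$ prescribed images occur with probability $O_\delta(n^{-j})$. This gives the last row. Two edges prescribe at least $k+1$ images, and there are $O(n^k)$ vertices in total. An edge and a pair $(i,v)$ prescribe at least $k$ images, and only $n$ vertices are eligible. No vertex uses two pairs.

In the other rows, the mean is, up to a factor $1+o(1)$,
$$\sum_y\ \sum_{\phi:A(y)\to V\text{ injective}}W(y)\prod_{x\in A(y)}\frac{\tilde q_x}n.\tag{4}$$
Each term involves boundedly many resources, all distinct. So averaging over the labels replaces $\tilde q$ by $q$. This gives the mean in the original process, up to an error $O(b/n)$ from non-injective maps, and (3) evaluates that mean. For $W_r$ we condition on the label $\ell$ of $r$ and count only uses in round $\ell$. The average is then at most $\pi_\ell(r)/\tilde\pi_\ell(r)\le1+\delta+O(\varepsilon)$.

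The maximum values of the terms in (4) sum to $O_\delta(b)$. Those involving a given resource, other than $r$ in the case of $W_r$, sum to $O_\delta(b/n)$. This is because the resource either prescribes a further image or restricts the sum to a single $H_i$. So the squared effects of the labels sum to $O_\delta(b^2/n)$. McDiarmid's inequality and a union bound prove the claim.

### 4.4 Rounding

**Lemma 7.** *Fix $K$ and $\delta$, and let $n$ be large. Suppose polynomially many items each have a probability distribution $p$ on their own set of at most $n$ options, with all $p(o)\le K/n$. Each option uses at most $\Delta+1$ resources, and each item has at most $k$ options using a given resource. Suppose the options using any one resource have total probability at most $1+3\delta$, and those using any two have total probability at most $Kn^{-1/2}$.*

*Let polynomially many functions $w$ from options to $[0,1]$ be given, and put $\bar w=\sum_op(o)w(o)$. Then we can choose an option for each item, and declare some items bad, so that the other items use disjoint resources. For each $w$, the chosen options have weight $(1+o(1))\bar w+O(\sqrt n)$, and the bad items contribute at most $5\delta\bar w+O(\sqrt n)$.*

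*Proof.* Adding dummy items, we may assume there are at least $n$ items. View each option as a hyperedge consisting of its item and its resources, padded with private vertices to size $\Delta+2$. Keep it independently with probability $np(o)/K$.

By Chernoff's inequality, with high probability all degrees are at most $d=(1+4\delta)n/K$ and all pair degrees are at most $2\sqrt n$. Also each $w$ with $\bar w\ge\sqrt n$ retains weight $(1+o(1))n\bar w/K$. Any smaller $w$ is dominated by a function with $\bar w=\sqrt n$. So (T3) gives a matching $M$ with
$$w(M)=(1+o(1))\frac{\bar w}{1+4\delta}+O(\sqrt n).$$
We require this also for the function $w^*$ that gives each option the expected $w$-weight of its item. Note that $\overline{w^*}=\bar w$.

Declare the items missed by $M$ bad, and let them choose options independently according to $p$. Their expected total weight is $\bar w-w^*(M)$. Chernoff's inequality finishes the proof. ∎

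*Proof of Proposition 5.* We choose $\phi$ round by round. For a statistic $W$, let $W^{\ell}$ be its expectation if the labelled process is continued from the choices made in rounds $1,\dots,\ell$.

In round $\ell$ we apply Lemma 7. The items are the vertices of that round, and their options are their possible images under the labelled process. Each $A(y)$ has at most one vertex in the round. Hence
$$W^\ell=C+\sum_xw(x,\phi(x)),\qquad W^{\ell-1}=C+\bar w,$$
where $C\ge0$ and the bounded function $w\ge0$ are determined by earlier rounds. So we can ensure that $W^\ell=(1+o(1))W^{\ell-1}+O(\sqrt n\max w)$.

For $W_r$ and $W_{r,r'}$ we have $\max w=O_\delta(1/n)$ in every round before the label of $r$, since a vertex using $r$ is still to be placed. When that label is reached, their conditional expectations are therefore at most $1+3\delta$ and $O_\delta(n^{-1/2})$. These are the hypotheses of Lemma 7, so the procedure can continue.

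We also track $W_S$, $W'_v$ and, for each $i$, the constant statistic $|V(H_i)|$, which has scale $n$. Call a term $W(y)$ of one of these *spoiled in round $\ell$* if $A(y)$ has a bad vertex in that round. These terms then have total conditional expectation at most $5\delta W^{\ell-1}+O(\sqrt n)$. We track their sum as a new statistic in later rounds.

All these scales $b$ are at least $n$, and $t$ is bounded. So each statistic ends within $o(b)$ of its mean, and its spoiled terms total $O(\delta b)$.

Erase the bad vertices. The other vertices use disjoint resources, so the maps are injective and the finished edges have distinct images in $G'$. The constant statistics show that each $H_i$ has $O(\delta n)$ unmapped vertices. The $W'_v$ show that each $v$ is missed $O(\delta n^{k-1})$ times. The $W_S$ show that the stubs and the uncovered edges are $O(\delta)$-sparse. ∎

## 5. Gadgets

In this section we work on an infinite vertex set. A *fresh* vertex is one not used so far.

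Put $g_0=0$ and $g_k=1$. Let $\Lambda$ be the group of signed $k$-graphs $f$ with $g_{|S|}\mid\deg_f(S)$ whenever $|S|\le k$. Write $f\equiv f'$ if $f-f'\in\Lambda$. Conditions 1–3 say that
$$G\equiv\sum_i\phi_i(H_i)\quad\text{for all bijections }\phi_i:V(H_i)\to V.\tag{5}$$

Links have boundedly many isomorphism types. Fix $c_1>0$ sufficiently small in terms of $k,\Delta,c$. The *palette* of $H_i$ is the set of link types occurring at least $c_1n$ times in $H_i$. A palette is *popular* if at least $c_1n^{k-1}$ of the $H_i$ have it, and its types are then *available*.

Only $O(c_1n^k)$ vertices lie in a graph with an unpopular palette or have a link outside their graph's palette. So some nonempty type is available, and robustness gives:

**(R)** $g_1$ is the gcd of $e(L)-e(L')$ over types $L,L'$ in a common popular palette. For $2\le j\le k$, $g_j$ is the gcd of the degrees of $(j-1)$-sets in available types.

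A *board* consists of distinct *centres* $u_1,\dots,u_s$ and $(k-1)$-graphs $L_1,\dots,L_s$ whose types lie in one popular palette. The $L_a$ are vertex-disjoint from each other and from the centres. The *states* of the board are the $k$-graphs $\sum_au_{\pi(a)}L_a$, where $\pi$ is a permutation. Its *dead sets* are the $k$-subsets of the sets $V(L_a)$. We must keep these free, because $H_i$ may have edges inside a neighbourhood.

A *switch* is a difference $(u-v)(L-L')$ of the two states of a board with two centres. Switches lie in $\Lambda$, so all states of a board are congruent. All $k$-octahedra lie in $\Lambda$ too.

A *gadget* is a finite family of boards together with a *root set* $R$. Its vertices outside $R$ are *private*. A *state* of the gadget is a sum of one state from each board. The gadget *offers* a family $\mathcal Y$ of $k$-graphs on $R$ if there is a $k$-graph $P$ such that:

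* $P+Y$ is a state for every $Y\in\mathcal Y$;
* the edges of $P$ and the dead sets of all boards are pairwise distinct, and each contains a private vertex.

When we combine gadgets, we always make the private vertices of each one fresh.

A simple signed $k$-graph $z$ is *realisable* if some gadget with root set $V(z)$ offers $z^-$ and $z^+$. An expression of $z$ as a sum of simple signed graphs is *clean* if each edge occurs at most once with each sign, and each edge occurring twice has a vertex outside $V(z)$. A clean sum of realisable terms is realisable: combine the gadgets, and add the cancelled edges to $P$.

Given a fresh *clone* $v'$ of each vertex $v$, let $\Phi$ be the substitution $v\mapsto v-v'$. For an edge $e$, the polynomial $\Phi e$ is an octahedron containing $e$, and every edge of $e-\Phi e$ contains a clone.

**Lemma 8.** *Every switch $s$ is realisable, and so is $s-\Phi s$. Every $k$-octahedron is realisable.*

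*Proof.* Put $r=k-1$, $y=L-L'$ and $s=(u-v)y$.

*Switches.* Identify the vertices of $y$ with distinct elements of a finite field $\mathbb F$. Introduce vertices $(x,a)$ for $x\in V(y)$ and $a\in\mathbb F$, with $(x,0)=x$ and the others fresh. For a polynomial $h$ over $\mathbb F$, let $y_h$ be the image of $y$ under $x\mapsto(x,h(x))$.

Any values at $r$ points are taken by exactly one polynomial of degree less than $r$, and by exactly one monic polynomial of degree $r$. Hence
$$s=\sum_{h\text{ monic},\ \deg h=r}(u-v)y_h\ -\sum_{h\ne0,\ \deg h<r}(u-v)y_h$$
is a clean sum of switches. Two distinct polynomials of degree at most $r$ agree in at most $r$ points. So the dead sets of these switches are distinct, and each has a fresh vertex. They avoid $u$ and $v$, so they lie in no state. The boards of these switches therefore realise $s$.

*An application of (T1).* Let $L$ be a nonempty $r$-graph and let $f$ be a simple $L$-divisible signed $r$-graph. We claim that $f$ is a clean sum of signed copies of $L$.

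Extend $V(f)$ by fresh vertices to a large set of size $N$, where $r!\,e(L)!$ divides $N-r+1$. The complete $r$-graph on this set is $L$-divisible. For each $r$-subset of $V(f)$ not in $f^+$, delete a copy of $L$ that has this subset as an edge. Choose the other vertices of these copies distinct and outside $V(f)$.

What remains is $Q+f^+$, where $Q$ has no edge inside $V(f)$. Both $Q+f^+$ and $Q+f^-$ are $L$-divisible, so both decompose by (T1). Subtracting the two decompositions proves the claim. The positive copies outnumber the negative ones by $\deg_f(\emptyset)/e(L)$.

Next suppose that the terms of a clean sum $f$ are paired as $L_a-L'_a$, with the two types in each pair from a common popular palette. Then $(u-v)f$ is realisable for vertices $u,v$ outside these terms. Indeed, write each pair as $(L_a-L^*_a)+(L^*_a-L'_a)$ with a fresh copy $L^*_a$ of $L_a$. This makes $(u-v)f$ a clean sum of switches.

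*Octahedra.* An $r$-octahedron has degree zero at every set of size less than $r$. Apply the claim to it with a nonempty available $L$, and pair the copies arbitrarily.

*The graph $s-\Phi s$.* We have
$$s-\Phi s=(u-v)\big((L-\Phi L)-(L'-\Phi L')\big)+(u'-v')\Phi y.$$
The last term is a sum of edge-disjoint octahedra, and it shares no edge with the first. By the claim, $L-\Phi L$ is a clean sum of copies of $L$ with one surplus positive copy; this is trivial if $L$ is empty. The same holds for $L'$, on a disjoint vertex set. Pair the two surplus copies with each other and the rest within their own type. ∎

**Lemma 9.** *Every nonzero $z\in\Lambda$ is a sum of switches, each of which meets $V(z)$ in a subset of an edge of $z$.*

*Proof.* Let $O=\prod_{i=1}^j(a_i-b_i)$ be a $j$-octahedron. We first find a sum of switches whose vector of $j$-degrees is $g_jO$. Its degrees at smaller sets then vanish. For $j=1$ this follows from (R).

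For $j\ge2$, take an available $L$ and a $(j-1)$-set $T\subseteq V(L)$. Place $T$ at $a_2,\dots,a_j$ and make the other vertices of $L$ fresh. Form the alternating sum of the $2^{j-1}$ copies obtained by replacing some of these $a_i$ by $b_i$, and multiply it by $a_1-b_1$. The result is
$$O\cdot\sum_{T\subseteq e\in L}(e\setminus T).$$
It is a sum of switches, as we see by subtracting one fixed fresh copy of $L$ from each copy. Its vector of $j$-degrees is $\deg_L(T)\,O$. By (R), an integer combination gives $g_jO$.

Now suppose an element of $\Lambda$ has degree zero at all sets of size less than $j$. By (T2), its vector of $j$-degrees is $g_j$ times a sum of octahedra. So we can subtract switches to remove the $j$-degrees for $j=1,\dots,k$ in turn. Hence $z$ is a sum of switches.

Let $\mathcal T$ be the family of subsets of edges of $z$. Give each vertex of $V(z)$ a fresh copy. For $T\in\mathcal T$, let $\pi_T$ rename each vertex of $V(z)\setminus T$ as its copy. Applying (1) to each edge gives
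$$z=\sum_{T\in\mathcal T}\sum_{T'\subseteq T}(-1)^{|T\setminus T'|}\pi_{T'}z.$$
Each $\pi_{T'}z$ is a sum of switches that meet $V(z)$ only inside $T'$. ∎

A gadget is *local for* a (signed) $k$-graph $Q$ if its root set is $V(Q)$ and each board meets $V(Q)$ in a subset of an edge of $Q$.

**Lemma 10.** *Every simple $z\in\Lambda$ is realised by a gadget that is local for $z$.*

*Proof.* Write $z=\sum_is_i$ as in Lemma 9. Give each $s_i$ its own clones $v^i$, with operator $\Phi_i$. For each $k$-set $e$, pair off its positive and negative occurrences in the $s_i$, leaving one unpaired occurrence if $z(e)\ne0$. Then
$$z=\sum_i(s_i-\Phi_is_i)+\sum_{(e,i)\text{ unpaired}}z(e)\Phi_ie+\sum_{(e,i,j)\text{ paired}}(\Phi_ie-\Phi_je).$$
For $e=v_1\cdots v_k$, expand each last term into $k$ octahedra by telescoping:
$$\Phi_ie-\Phi_je=\sum_{a=1}^k\ \prod_{b<a}(v_b-v_b^i)\cdot(v_a^j-v_a^i)\cdot\prod_{b>a}(v_b-v_b^j).$$
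All terms are now realisable by Lemma 8. We check that the sum is clean. Each edge that occurs determines $e$ when its clones are replaced by their originals.

* An edge without clones occurs only in an unpaired term, and so at most once.
* An edge whose clones all have index $i$ occurs once in $s_i-\Phi_is_i$ and once among the octahedra of the occurrence $(e,i)$.
* An edge with both $i$-clones and $j$-clones occurs in two telescoping terms: $a$ is the position of its last $i$-clone or of its first $j$-clone.

Edges containing clones have total coefficient zero, so their two signs are opposite. Thus $z$ is realisable. Every board used meets $V(z)$ inside some $V(s_i)$, so the gadget is local. ∎

Boards with more than two centres let us pass from two alternatives to any number.

**Lemma 11.** *If $Y_0,\dots,Y_h$ are congruent subgraphs of a $k$-graph $Q$, then some gadget local for $Q$ offers all of them.*

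*Proof.* For each $e\in Y_0$ take a board with $h+1$ centres and nonempty links, having a state $M_{e,0}$ that contains $e$. Let all its vertices outside $e$ be fresh. Shifting the centres cyclically gives edge-disjoint states $M_{e,0},\dots,M_{e,h}$. Put $M_a=\sum_eM_{e,a}$ and write $M_0=Y_0+P_0$.

For $1\le a\le h$, the $k$-graphs $M_a$ and $Y_a+P_0$ are edge-disjoint and congruent. Lemma 10 gives a gadget $\Gamma_a$ offering both.

To obtain $Y_a$, put the boards in state $M_a$. Let $\Gamma_b$ supply $M_b$ for each $b\ne a$, and if $a\ge1$ let $\Gamma_a$ supply $Y_a+P_0$. Apart from the fixed parts of the $\Gamma_b$, the total is
$$Y_a+P_0+M_1+\dots+M_h.$$
A dead set of one of the new boards contains a fresh vertex of that board and none of its centres. So it differs from all these edges and from all other dead sets. Each edge of each $M_a$ meets $V(Q)$ inside an edge of $Y_0$, so the whole gadget is local. ∎

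If $z$ or $Q$ has boundedly many edges, the gadgets in Lemmas 10 and 11 can be taken to have bounded size. Indeed, there are only boundedly many inputs up to isomorphism, and boundedly many possible sets of popular palettes.

## 6. A sparse generating set

In the next lemma it is essential that the bounds do not depend on $p$ or $\theta$.

**Lemma 12.** *Let $1/n\ll p\ll\theta$, and let $X$ be a $2p$-sparse $k$-graph on $V$. There are a $\theta$-sparse $k$-graph $B\supseteq X$ on $V$ and a family $\mathcal R$ of elements of $\Lambda$ supported on $B$, with repetitions allowed, such that:*

* *each $z\in\mathcal R$ has $\sum_e|z(e)|=O(1)$, and each edge lies in $O(1)$ members of $\mathcal R$;*
* *every simple $f\in\Lambda$ supported on $X$ is the sum of a subfamily of $\mathcal R$.*

*Proof.* It suffices to express $f$ with bounded integer coefficients, since we may include boundedly many copies of each generator and of its negative.

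Write $x_v$ for the variable of $v\in[n]$, and put $\partial=\sum_v\partial/\partial x_v$. For a homogeneous integer polynomial $f$ of degree $k$, put $\partial_if=\partial^{k-i}f/(k-i)!$. This has integer coefficients. If $f$ is squarefree, it is the vector of $i$-degrees of $f$. Let $\hat\Lambda$ consist of all $f$, squarefree or not, with $g_i\mid\partial_if$ for $0\le i\le k$.

*Step 1: removing repeated variables.* Split $[n]$ into intervals, called *windows*, of lengths between $2k$ and $4k$. We construct a linear map $\Psi$ from integer polynomials of degree at most $k$ to squarefree ones. It fixes squarefree polynomials, commutes with $\partial$, and preserves the degree in each window.

First let $\mu$ be a non-squarefree monomial of degree $j$ in one window, and use induction on $j$. The vector of $i$-degrees of $\Psi(\partial\mu)$ is
$$(j-i)\,\Psi\big(\partial^{j-i}\mu/(j-i)!\big).$$
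So (T2) gives a signed $j$-graph $\Psi\mu$ in the window with $\partial\Psi\mu=\Psi\partial\mu$. For a general monomial, multiply over the windows. By the Leibniz rule, $\Psi$ still commutes with $\partial$.

We use the same choices in windows of the same length, so the image of each monomial has bounded coefficients. Also $\Psi\hat\Lambda\subseteq\Lambda$.

*Step 2: a basis.* Choose a prime $M$ with $p\ll1/M\ll\theta$. Split $[n]$ into intervals $I_1,\dots,I_s$, called *blocks*, of lengths between $M$ and $2M$. For $\tau\in\mathbb Z_M$, let $y_{a,\tau}$ be the variable of the first vertex of $I_a$ congruent to $\tau$. A *short difference* is $b_v=x_{v+1}-x_v$, where $v$ and $v+1$ lie in one block. Consider the products
$$\beta=b_{v_1}\cdots b_{v_i}\cdot\prod_{l=i+1}^{j}(y_{a_l+1,\tau}-y_{a_l,\tau})\cdot y_{1,\tau}^{\,k-j}\qquad(0\le i\le j\le k).\tag{6}$$
Here the $v$'s and the $a$'s range over multisets. For $i<k$, the value of $\tau$ is determined by
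$$v_1+\dots+v_i+(k-i)\tau\equiv0\pmod M.\tag{7}$$
Call $j$ the *order* of $\beta$.

If we took $\tau=0$ throughout, the products (6) would be the monomials in a $\mathbb Z$-basis of the linear forms. Now $y_{a,\tau}-y_{a,0}$ is a combination of short differences. So using (7) instead changes $\beta$ only by terms with larger $i$ and no smaller order. By unitriangularity, the products (6) form a $\mathbb Z$-basis of the homogeneous polynomials of degree $k$. For each $j$, the elements of order at least $j$ span the same group in the two bases.

Let $d_j\ge0$ generate the ideal of integers $d$ with $g_l\mid\binom{k-j}{k-l}d$ for all $l\ge j$. Then $d_j=O(1)$. The operator $\partial$ kills differences. So if $y$ is a variable and $f_j$ is a homogeneous polynomial of degree $j$ in differences, then
$$\partial_l(y^{k-j}f_j)=\binom{k-j}{k-l}y^{l-j}f_j\quad(l\ge j),\qquad\partial_l(y^{k-j}f_j)=0\quad(l<j).$$
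Hence $d_j\beta\in\hat\Lambda$ for each $\beta$ of order $j$. The formula also shows that, in the basis with $\tau=0$, the order-$j$ coefficients of any $f\in\hat\Lambda$ are multiples of $d_j$.

The same holds in the basis (6), by induction on $j$. Subtract the terms of order less than $j$, which lie in $\hat\Lambda$. The remainder is a multiple of $d_j$ modulo the span of the elements of order greater than $j$, and this span is common to both bases.

*Step 3: sparsity.* Grade polynomials by their degrees in the blocks. For fixed $v_1,\dots,v_i$, the products (6) span $b_{v_1}\cdots b_{v_i}$ times the forms of degree $k-i$ in $y_{1,\tau},\dots,y_{s,\tau}$. This is a graded subgroup. So if $f$ is supported on $X$, an element with $i=k$ can occur in its expansion only if it has the same block degrees as some edge of $X$.

Keep these elements and all those with $i<k$. For each kept $\beta$, of order $j$, put $z_\beta=\Psi(d_j\beta)\in\Lambda$. Every $f\in\Lambda$ supported on $X$ satisfies $f=\Psi f$, so it is an integer combination of the $z_\beta$.

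Each variable occurs in at most five of the linear factors used in (6). So each monomial occurs in at most $5^k$ basis elements, and each edge lies in $O(1)$ of the $z_\beta$. Each $z_\beta$ has bounded size and bounded coefficients.

Let $B_1$ be the union of $X$ and the supports of the $z_\beta$. By (7), an edge arising from $i<k$ has vertex sum within $O(1)$ of a multiple of $M$. An edge arising from $i=k$ is obtained from an edge of $X$ by moving each vertex by $O(M)$. So $B_1$ is $O(1/M+M^kp)$-sparse, and hence $O(1/M)$-sparse.

*Step 4: bounding the coefficients.* Let $N$ be the product of the nonzero $g_j$. Given a simple $f\in\Lambda$ supported on $X$, reduce its coefficients modulo $kN$ to get
$$f=\sum_\beta c_\beta z_\beta+kNf',\qquad0\le c_\beta<kN.$$
Then $f'\in\Lambda$ is supported on $B_1$ and has bounded values. It remains to generate $kNf'$.

If $g_1\ne0$, take an expander on the set $B_1$. Add the generator $kN(e-e')\in\Lambda$ for each of its edges $ee'$. The values of $f'$ sum to zero, so (T4) applies.

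If $g_1=0$, then all vertex degrees of $f'$ vanish. Use Lemma 3 to choose, for each $e\in B_1$, a $k$-set $A_e\subseteq V\setminus e$. We may assume that the sets $e\cup A_e$ are $O(1/M)$-sparse, and that their $k$-subsets other than $e$ are distinct and outside $B_1$. For $v\in e$ put
$$t_{e,v}=x_v\,\partial A_e-(k-1)A_e.$$
This has coefficient sum $1$, degree $k$ at $v$, and degree $0$ at every other vertex.

For each $v$, take an expander on the edges of $B_1$ containing $v$. Add the generator $N(t_{e,v}-t_{e',v})$ for each of its edges $ee'$. For each $e\in B_1$, also add $N(ke-\sum_{v\in e}t_{e,v})$. All these lie in $\Lambda$, and
$$kNf'=\sum_ef'(e)\,N\Big(ke-\sum_{v\in e}t_{e,v}\Big)+\sum_v\sum_{e\ni v}f'(e)\,Nt_{e,v}.$$
Since $\sum_{e\ni v}f'(e)=0$, we can apply (T4) to the last sum for each $v$.

In both cases, let $B$ be the union of $X$ and the supports of all generators. ∎

## 7. Proof of Theorem 1

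We first combine Sections 5 and 6 into an absorber.

**Proposition 13.** *Let $1/n\ll p\ll\theta$. Let $X$ and $J$ be $2p$-sparse $k$-graphs on $V$, and let $Y_0\subseteq X$. There are a family of boards of bounded size in $V$, with $\theta$-sparse vertex sets, and a $k$-graph $P$ such that:*

* *the edges of $P$ and the dead sets are distinct and lie outside $X\cup J$;*
* *$P+Y$ is a state for every $Y\subseteq X$ with $Y\equiv Y_0$.*

*Proof.* Take $p\ll\theta'\ll\theta$, and let $B$ and $\mathcal R$ be given by Lemma 12 with $\theta'$. Write each $z\in\mathcal R$ as a sum of $\sum_e|z(e)|$ terms $\pm e$, called *occurrences*. Give each occurrence $o=\pm e$ its own fresh clones outside $V$, and put $w_o=\pm(e-\Phi_oe)$ with the same sign. Then $w_o\equiv o$. The $w_o$ are simple and edge-disjoint, and all their edges contain clones.

For each $z\in\mathcal R$, Lemma 10 gives a bounded local gadget offering $\sum_{o\in z}w_o^-$ and $\sum_{o\in z}w_o^+$.

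For each $e\in B$, let $Q_e$ consist of $e$ and the edges of the $w_o$ for all occurrences $o$ of $e$. Lemma 11 gives a bounded local gadget offering every subgraph of $Q_e$ congruent to
$$Y_0(e)\,e+\sum_{o\text{ of }e}w_o^+.\tag{8}$$

Let $Y\subseteq X$ with $Y\equiv Y_0$. Write $Y-Y_0$ as the sum of a subfamily of $\mathcal R$, and call its members and their occurrences *active*. Let the gadget of $z$ supply $\sum_{o\in z}w_o^+$ if $z$ is active, and $\sum_{o\in z}w_o^-$ otherwise. Let the gadget of $e$ supply
$$Y(e)\,e+\sum_{o\text{ of }e\text{ active}}w_o^-+\sum_{o\text{ of }e\text{ inactive}}w_o^+.$$
This is congruent to (8), because the active occurrences of $e$ sum to $(Y(e)-Y_0(e))e$. The total supplied is $Y+\sum_o(w_o^++w_o^-)$. So the combined gadget, with root set $V$, offers every such $Y$.

Each private vertex lies in boundedly many boards. By locality, each board meets $V$ inside an edge of $B$, and each edge of $B$ accounts for boundedly many boards. Apply Lemma 3 with the vertex sets of the boards as cells, avoiding $X\cup J$. ∎

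*Proof of Theorem 1.* Choose
$$1/n\ll\varepsilon\ll\alpha\ll\alpha'\ll p'\ll p\ll\theta\ll\mu\ll\eta\ll c_1.$$
Let $\bar G$ be the complement of $G$. It is $\varepsilon$-sparse.

**Step 1: the reserve.** Take nested binomial random $k$-graphs $X^{**}\subseteq X^*$ on $V$, with densities $p'$ and $p$. Put
$$X=X^*\cap G,\qquad X'=X^{**}\cap G,\qquad Y_0=X\setminus X'.$$
Fix an outcome in which $X^*$ is $p$-typical and all vertex degrees of $X'$ are $p'\binom{n-1}{k-1}\pm2\varepsilon n^{k-1}$. Apply Proposition 13 with $J=\bar G$. Fix *initial* states of the boards that sum to $P+Y_0$.

**Step 2: building the boards into the $H_i$.** For each popular palette, choose $\mu n^{k-1}$ graphs $H_i$ with that palette. Call them *absorbing*.

Assign the boards one at a time. Each goes to an absorbing graph of the right palette that has so far received fewer than $\sqrt\theta\,n$ boards, all vertex-disjoint from it. By sparsity, these requirements exclude only $O(\sqrt\theta\,n^{k-1})$ graphs, so the assignment succeeds.

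Consider an absorbing graph $H_i$. For each link $L$ of each of its boards, choose a vertex $x\in V(H_i)$ with a link of that type. Keep the chosen vertices at pairwise distance at least 4. This is possible because each type in the palette occurs at least $c_1n$ times. Map the link of $x$ isomorphically onto $L$, and map $x$ to the centre joined to $L$ in the initial state.

No edge meets two of the sets $N[x]$. So the finished edges are mapped, without repetition, onto $P+Y_0$ and some dead sets. Each nonempty stub lies in a single board, and each board accounts for boundedly many, so the stubs are $O(\mu)$-sparse.

Apply Lemma 4(a) in the complete $k$-graph, which is $1$-typical. Avoid $\bar G$, $X$, $P$ and the dead sets. We obtain edge-disjoint embeddings of the absorbing graphs, whose union $A\subseteq G$ is $\eta/2$-sparse and satisfies $A\cap X=Y_0$.

Permuting the images of the chosen vertices of a board keeps the map bijective. It changes the sum of the embedded graphs by exactly the difference of the two states. Therefore
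$$A-Y_0+Y\text{ decomposes into the absorbing graphs whenever }Y\subseteq X\text{ and }Y\equiv Y_0.\tag{9}$$

**Step 3: the bulk.** Among the other $H_i$, choose *covering* graphs with $e(X')+O(n)$ edges in total. There are $\Theta(p'n^{k-1})$ of them. Call all remaining graphs *bulk* graphs.

Put $G'=G\setminus(A\cup X)=G-A-X'$. Every $(k-1)$-set has degree at least $(1-\eta)n$ in $G'$. By condition 1, the bulk graphs have $e(G')+O(n)$ edges.

We check the remaining hypothesis of Proposition 5. If $g_1=0$, then $G$ and $A$ are regular, so (A) holds with $4\varepsilon$ in place of $\varepsilon$.

If $g_1\ne0$, fix an integer nearest to $\bar d_i$ for each $i$. Let $Z$ be the set of vertices whose degree differs from the integer fixed for their graph. Then $g_1(Z)=0$, so $|Z|>cn^k$ by robustness. At least half of $Z$ lies in bulk graphs, and each of these vertices contributes at least $1/4$ to the sum in (B). So (B) holds.

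Apply Proposition 5, and then Lemma 4(b) with the typical $k$-graph $X^*$, $J=\bar G$ and $\beta=\alpha'$. This embeds the bulk graphs edge-disjointly in $G'\cup X$. They use an $\alpha'$-sparse part of $X$ and leave a $2\alpha'$-sparse part $R$ of $G'$ uncovered.

**Step 4: covering $R$.** Assign the edges of $R$ greedily to the covering graphs, so that each receives a matching of at most $\sqrt{\alpha'}\,n$ edges. As in Step 2, this succeeds because $\alpha'\ll p'$.

In each covering graph choose the required number of edges, such that no edge meets two of them, and map them onto the matching. The stubs are $O(p')$-sparse. Apply Lemma 4(a) in $X^*$, avoiding $\bar G$ and the edges of $X$ used in Step 3.

The bulk and covering graphs now decompose $G'+X-Y$ for some $Y\subseteq X$.

**Step 5: absorption.** The current images of all the $H_i$ sum to
$$A+G'+X-Y=G+Y_0-Y.$$
By (5), $Y\equiv Y_0$. By (9), the absorbing graphs can be re-embedded so as to decompose $A-Y_0+Y$. The images of all the $H_i$ then sum to exactly $G$, which is the required decomposition. ∎
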